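\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}\ \ }

\begin{document}

\title{Forms in Many Variables over Arithmetic Function Fields}
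\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11D72, 11E76; Secondary 11P55, 14G05, 14G22}
\keywords{Birch's theorem, Brauer's theorem, function field, patching, circle method}

\begin{abstract}
We prove that a system of forms of odd degrees over $\Q(t)$ has a nontrivial zero as soon as the number of variables is large in terms of the degrees. The same is true over the function field of any curve over a number field. The degrees may be arbitrary if the number field is totally imaginary, or is replaced by a $p$-adic field. The proof combines patching on the Berkovich line with a mean value estimate for polynomials whose exponent does not depend on their degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A basic question about a field is whether forms of given degrees have a common zero once they have enough variables. Brauer \cite{Brauer} reduced the question to diagonal forms, and answered it for $p$-adic fields. Peck \cite{Peck} treated totally imaginary number fields. Birch \cite{Birch57} proved the statement for forms of odd degrees over any number field. Fields with these properties are now called Brauer fields and Birch fields, see \cite{BDS,LS}.

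For function fields, the classical tool is the method of Tsen and Lang \cite{Lang52}. Consider a form of degree $d$ in $n$ variables whose coefficients are polynomials of degree $e$ over a field $k$. Substituting unknown polynomials of degree $b$ gives $db+e+1$ equations in $n(b+1)$ unknowns over $k$. This yields a bound for $n$ independent of $e$ when systems over $k$ can be solved with a number of variables \emph{linear} in the number of equations. Finite fields and algebraically closed fields have such a bound, and so does $\R$ in odd degree. The bounds available for $\Q_p$ and $\Q$ are not linear, see for instance \cite{Wooley}. The Ax--Kochen theorem \cite{AK} does not help for a fixed $p$, because its exceptional primes depend on $e$.

Quadratic forms have been treated by other means. Over the function field of a $p$-adic curve, nine variables suffice. This is due to Parimala and Suresh \cite{PS} for odd $p$, with another proof in \cite{HHK}, and to Leep \cite{Leep} for all $p$, using work of Heath-Brown \cite{HB}. For curves over totally imaginary number fields, a bound was obtained conditionally in \cite{LPS}, and an unconditional one is the subject of a 2020 preprint of Suresh. In higher degree, we know of no earlier bound even for a single cubic form over $\Q(t)$.

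In this paper, we extend the theorems of Birch and Peck to function fields of curves.

\begin{thm}\label{thm:main}
Let $k$ be a number field, let $K$ be a finite extension of $k(t)$, and let $d_1,\dots,d_r$ be positive integers. Assume one of the following:
\begin{enumerate}
\item all $d_i$ are odd;
\item $k$ is totally imaginary.
\end{enumerate}
Then there is an integer $n=n(K;d_1,\dots,d_r)$ such that any forms of degrees $d_1,\dots,d_r$ over $K$ in at least $n$ variables have a common nontrivial zero over $K$.
\end{thm}

The proof has a local half and a global half. The local half gives a bound which is the same for all $p$-adic fields, including those whose residue characteristic divides the degree.

\begin{thm}\label{thm:local}
Let $k$ be a finite extension of $\Q_p$, and let $d\ge2$. Every diagonal form of degree $d$ over $k(t)$ in at least $d^{(d+4)(d-1)}$ variables is isotropic.
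\end{thm}

We prove this by the patching method of Harbater, Hartmann and Krashen \cite{HHK}, in the Berkovich setting of Mehmeti \cite{Mehmeti}. Those works use a rational group acting transitively on the variety. In its place we use translations along chains of lines. The resulting parametrization is in the spirit of Morin's unirationality construction \cite{Morin}. What matters here is that general local points lift to it.

The global half is a weak form of the Hasse principle.

\begin{thm}\label{thm:global}
Let $k$ be a number field, and let $d\ge2$. There is an integer $s=s(d,[k:\Q])$ with the following property. Let $a_1,\dots,a_n$ be nonzero, pairwise coprime binary forms of the same degree over $k$. Assume that there are disjoint subsets $I_1,\dots,I_{2d}$ of $\{1,\dots,n\}$ such that:
\begin{enumerate}
\item each $I_j$ has more than $d^3$ elements, and at least $2s$ indices lie in no $I_j$;
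\item each form $\sum_{i\in I_j}a_iT_i^d$ is isotropic over $k_v(t)$ for every place $v$ of $k$.
\end{enumerate}
Then $\sum_i a_iT_i^d$ is isotropic over $k(t)$.
\end{thm}

For this we apply the circle method to the Tsen--Lang system. The general theorems of Birch \cite{Birch62} and Rydin Myerson \cite{RM} do not cover it. Indeed, evaluation at a value of $t$ gives a linear combination of the equations which involves only $n$ linear forms, while the number of equations is unbounded. Over finite fields, systems of this shape were treated uniformly in $b$ by Browning and Vishe \cite{BV}, using Diophantine approximation in $\mathbb F_q[t]$. Our substitute over $\Z[t]$ is Proposition \ref{prop:bilinear}, which rests on a lower bound for the height of a resultant.

\begin{corollary}\label{cor:padic}
Let $K$ be a finite extension of $\Q_p(t)$. Then the conclusion of Theorem \ref{thm:main} holds over $K$ for all degrees $d_1,\dots,d_r$.
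\end{corollary}

\begin{corollary}\label{cor:sections}
Let $B$ be a smooth, projective, geometrically connected curve over a number field $k$, and let $d$ be odd. If $n$ is large in terms of $B$ and $d$, then every flat family of degree $d$ hypersurfaces in $\PP^n$ over $B$ has a section defined over $k$.
\end{corollary}

Our bounds are far from polynomial in the degrees, and we do not treat function fields in two or more variables.

Section \ref{sec:local} contains the proof of Theorem \ref{thm:local}. Section \ref{sec:bilinear} establishes the bilinear estimate, and Section \ref{sec:global} deduces Theorem \ref{thm:global} from it. Theorem \ref{thm:main} and the corollaries are proved in Section \ref{sec:conclude}.

\subsection{Notations and terminologies}

A form is \emph{isotropic} if it has a nontrivial zero. The coefficients of a diagonal form are always assumed nonzero, since otherwise it is isotropic. A binary form $a(t_0,t_1)$ is regarded as the element $a(1,t)$ of the function field. Binary forms are \emph{coprime} if they have no common zero on $\PP^1$.

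Let $V_b$ be the $\Z$-module of integral binary forms of degree $b$. For a polynomial $U$, denote by $|U|$ the largest absolute value of its coefficients, and by $\cont(U)$ their greatest common divisor. Put
\[
V_b(P)=\{U\in V_b:|U|\le P\},\qquad \T_b=\operatorname{Hom}(V_b,\R/\Z).
\]
Tori carry their Haar probability measures. For $\beta\in\T_c$, let $\|\beta\|$ be the largest distance from $\beta(W)$ to $0$, as $W$ runs over the monomials of degree $c$. For $U\in V_b$ and $\alpha\in\T_{b+c}$, define $U\alpha\in\T_c$ by $(U\alpha)(W)=\alpha(UW)$. We write $\ee(x)=\exp(2\pi ix)$, and $\E$ for expectation.

The parameter $P$ is a large integer, and $\varepsilon>0$ is arbitrarily small. Constants implied by $\ll$ and $O(\cdot)$ may depend on $\varepsilon$, on all degrees, and on the given equation. In particular they may depend on $b$. The exponents denoted by $C$ and $s$ never depend on $b$.

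\section{Diagonal forms over $p$-adic function fields}\label{sec:local}

In this section $k$ is a finite extension of $\Q_p$, and $n_0=d^{d+4}$. We write $\PP^{1,\mathrm{an}}$ for the Berkovich line over $k$, and $\cH(x)$ for the completed residue field of a point $x$. For a connected affinoid domain $W$, let $\cM(W)$ be the fraction field of $\cO(W)$.

\subsection{Zeros near a point of the Berkovich line}

\begin{lemma}\label{lem:approx}
Let $F=\sum_{i=1}^n a_iT_i^d$ be a form over a field $L$. Assume one of the following:
\begin{enumerate}
\item $L$ is a finite extension of $\Q_p$, and $n\ge d^{d+3}$;
\item $L=k(t)$, with an absolute value extending that of $k$, and $n\ge d^{d+4}$.
\end{enumerate}
Then there are $T\in L^n$ and an index $i$ such that $|F(T)|<|d|^2\,|a_iT_i^d|$.
\end{lemma}

\begin{proof}
Suppose first that $p\nmid d$. The value group has rational rank at most $2$, so it has at most $d^2$ classes modulo $d$-th powers. The residue field has transcendence degree at most $1$ over $\mathbb F_p$, so it is $C_2$ by \cite{Lang52}. Since $n>d^4$, after rescaling we may assume that more than $d^2$ of the $a_i$ are units. A lift of a nontrivial zero of the reduction of this subform is the required $T$.

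Now suppose that $p\mid d$, and put $m=d+2v_p(d)$. Then $p^m\le d^{d+2}$. In case (1) let $V=V'=L$. In case (2) we may assume that the $a_i$ are polynomials of degree at most $e$. Let $V$ and $V'$ be the spaces of polynomials over $k$ of degree at most $b$ and $db+e$, with $b$ large. In both cases
\begin{equation}\label{eq:count}
n\dim_{\Q_p}V>d(p^m-1)\dim_{\Q_p}V'.
\end{equation}
Choose bases of the $\Z_p$-lattices
\[
\Lambda_i=\{f\in V:|a_if^d|\le1\},\qquad \Lambda'=\{g\in V':|g|\le1\}.
\]
The map $F\colon\bigoplus\Lambda_i\to\Lambda'$ is given by forms $f_j(y)$ of degree $d$ with coefficients in $\Z_p$.

We use the extension of Chevalley's argument to prime powers, see \cite{Schanuel}. By Lucas' theorem, the polynomial
\[
\prod_j\binom{f_j(y)-1}{p^m-1}
\]
is $1$ modulo $p$ if $p^m$ divides every $f_j(y)$, and is $0$ modulo $p$ otherwise. By \eqref{eq:count} its degree is less than the number of variables. Hence its alternating sum over the vectors $y$ with entries in $\{0,1\}$ vanishes. Since $y=0$ contributes a unit, so does some $y\neq0$. The corresponding $T$ has $F(T)\in p^m\Lambda'$, and $T_i\notin p\Lambda_i$ for some $i$. Thus $|F(T)|\le|p|^d|d|^2$ and $|a_iT_i^d|>|p|^d$.
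\end{proof}

Put $u=F(T)/(a_iT_i^d)$. The binomial series for $(1-u)^{1/d}$ converges when $|u|<|d|^2$. Multiplying $T_i$ by it turns $T$ into a nontrivial zero of $F$.

\begin{corollary}\label{cor:zeros}
\begin{enumerate}
\item Let $E$ be a finite extension of $\Q_p$, or the field $\cH(x)$ for some $x\in\PP^{1,\mathrm{an}}$. Then every diagonal form over $E$ of degree at most $d$ in $n_0$ variables is isotropic.
\item Let $F$ be a diagonal form of degree $d$ in $n_0$ variables over $k(t)$. Every $x\in\PP^{1,\mathrm{an}}$ has an open neighborhood such that $F$ is isotropic over $\cM(W)$ for each connected affinoid domain $W$ inside it.
\end{enumerate}
\end{corollary}

\begin{proof}
If $x$ is a rigid point, then $\cH(x)$ is finite over $k$. Otherwise $k(t)$ is dense in $\cH(x)$, and so represents every class modulo powers of a given exponent. Hence (1) follows from Lemma \ref{lem:approx}.

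For (2), it suffices to find $T\in k(t)^{n_0}$ and $i$ with $|u(x)|<|d|^2$, as this condition is open in $x$. If $x$ is not rigid, apply Lemma \ref{lem:approx}(2). If $x$ is rigid, then at least $n_0/d$ of the coefficients have the same order at $x$ modulo $d$. After rescaling they are units at $x$. Apply Lemma \ref{lem:approx}(1) to their values at $x$, and lift the resulting vector.
\end{proof}

\subsection{A parametrization by chains of lines}

Let $n=n_0^{d-1}$, and divide the $n$ variables into \emph{blocks} of size $n_0$. Let $F$ be a diagonal form of degree $d$ in these variables, and let $X=\{F=0\}\subset\A^n\smallsetminus\{0\}$.

\begin{proposition}\label{prop:param}
Suppose that $F$ is defined over a field $M$ of characteristic zero, and that its restriction to each block is isotropic over $M$. Then there are a dense open subset $X^\circ\subset X$ and a rational map $\varphi\colon\A^m\dashrightarrow X$, both defined over $M$, with the following property. If $E\supset M$ is a field as in Corollary \ref{cor:zeros}(1), then every $x\in X^\circ(E)$ is the image of a point of $E^m$ at which $\varphi$ is regular and smooth.
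\end{proposition}

\begin{proof}
Take a rooted tree of height $d-1$ in which every vertex of positive height has $n_0$ children. Its leaves are the variables, and its vertices of height one are the blocks. Attach a scalar $\lambda_\mu$ to each vertex $\mu$ other than the root. Let $e_\nu$ be the coordinate vector if $\nu$ is a leaf, and otherwise put $e_\nu=\sum_\mu\lambda_\mu e_\mu$, the sum being over the children of $\nu$.

At the leaves we fix $\lambda_\mu\in M$ so that $e_\nu\ne0$ and $F(e_\nu)=0$ for every block $\nu$. The other $\lambda_\mu$ are variables. Let $\A^m$ be the affine space of pairs $(x,\lambda)$ with $x\in\A^n$.

For $j\ge1$, let $c_{\nu,j}(x,\lambda)$ be the coefficient of $z^j$ in $F(x+ze_\nu)$. Since $F$ is diagonal,
\begin{equation}\label{eq:recursion}
c_{\nu,j}=\sum_\mu\lambda_\mu^j\,c_{\mu,j}.
\end{equation}
Let $Y_h\subset\A^m$ be the locus where $\deg_zF(x+ze_\nu)\le d-h'$ for every vertex $\nu$ of height $h'\le h$. Then $Y_1=\A^m$. By \eqref{eq:recursion}, $Y_h$ is cut out in $Y_{h-1}$ by the equations
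\begin{equation}\label{eq:vertex}
c_{\nu,d-h+1}=0,\qquad \nu\text{ of height }h.
\end{equation}
Put $Y=Y_{d-1}\cap\{x\in X\}$. Call a point of $Y$ \emph{good} if all the variables $\lambda_\mu$ are nonzero, and $c_{\nu,d-h}\ne0$ for every $h$ and every $\nu$ of height $h$.

We first construct a rational retraction $Y_{h-1}\dashrightarrow Y_h$ for $2\le h\le d-1$. Put $j=d-h+1$. For each $\nu$ of height $h$, choose a child $\mu$, and a child $\mu'$ of $\mu$ with $\lambda_{\mu'}$ not identically zero. Consider the translation $x\mapsto x+ze_{\mu'}$ on $Y_{h-1}$.

On the support of $\mu'$, or of any descendant $\nu'$ of it, this is a translation along $e_{\mu'}$ or $e_{\nu'}$. So the degree conditions at those vertices are preserved. The polynomial attached to $\mu'$ has degree at most $j+1$, so $c_{\mu',i}$ is unchanged for $i>j$. Thus the degree condition at $\mu$ is preserved too. The other vertices of height less than $h$ are unaffected, so the translation preserves $Y_{h-1}$.

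The translation increases $c_{\nu,j}$ by
\[
(j+1)\,\lambda_\mu^j\lambda_{\mu'}^j\,c_{\mu',j+1}\,z .
\]
Solving \eqref{eq:vertex} for $z$, separately for each $\nu$, gives the retraction. On $Y_{d-1}$, the form $F$ has degree at most one in the direction of the root vector, so one more translation achieves $F=0$. The composite $\rho\colon\A^m\dashrightarrow Y$ is regular at good points, and is the identity on $Y$ near them. Let $\varphi$ be $\rho$ followed by the projection $Y\to X$.

The equation \eqref{eq:vertex} at $\nu$ only involves the scalars attached to descendants of $\nu$. Its derivative with respect to the scalar of a child $\mu$ is $j\lambda_\mu^{j-1}c_{\mu,j}$, which is nonzero at a good point. Hence $Y\to X$ is smooth at good points, and so is $\varphi$.

Let $X^\circ$ be the locus where $c_{\nu,j}\ne0$ for all blocks $\nu$ and all $1\le j\le d-1$. It is dense, because these are nonzero forms in $x$ of degree less than $d$. We lift $x\in X^\circ(E)$ to a good point by induction on the height.

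Let $\nu$ have height $h\ge2$, and put $j=d-h+1\ge2$. Assume that $c_{\mu,i}\neq0$ for all children $\mu$ and all $1\le i\le j$. The smooth projective hypersurface $\sum_\mu c_{\mu,j}\lambda_\mu^j=0$ is geometrically irreducible, and has an $E$-point. Since $E$ is complete, its $E$-points are Zariski dense. Choose one at which all $\lambda_\mu$ are nonzero, and the forms \eqref{eq:recursion} of degrees $1,\dots,j-1$ do not vanish. This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We keep $n$, $F$ and $X$ as above, with $F$ defined over $k(t)$.

\step{1} We recall some standard facts, see \cite[Chapter 4]{Berkovich} and \cite{Mehmeti}. The space $\PP^{1,\mathrm{an}}$ is a compact tree. Each point has a basis of connected affinoid neighborhoods whose boundaries are finite sets of type $3$ points. There are exactly two branches at a point of type $3$. If $\Sigma$ is a nonempty finite set of such points, then the closures of the components of its complement are affinoid domains. We call these the \emph{pieces}.

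By compactness and Corollary \ref{cor:zeros}(2), we can choose $\Sigma$ so that every block of $F$ is isotropic over $\cM(W)$ for every piece $W$. The adjacency graph of the pieces is a tree. Coloring it with two colors, we obtain
\[
\PP^{1,\mathrm{an}}=W_1\cup W_2,\qquad W_1\cap W_2=\Sigma,
\]
where each $W_i$ is a disjoint union of pieces.

Put $E=\prod_{\eta\in\Sigma}\cH(\eta)$, with the maximum norm. By weak approximation, $k(t)$ is dense in $E$. Since $H^1(\PP^{1,\mathrm{an}},\cO)=0$, the sum map $\cO(W_1)\oplus\cO(W_2)\to E$ is onto. By the open mapping theorem, there is $\Gamma\ge1$ such that every $y\in E$ equals $y_1+y_2$, with $y_i\in\cO(W_i)$ and $\|y_i\|\le\Gamma\|y\|$.

\step{2} Apply Proposition \ref{prop:param} over $\cM(W)$ for each piece $W$. Extending scalars to $E$, we obtain two maps $\varphi_1$ and $\varphi_2$, one for each color. For each $\eta\in\Sigma$, the set $X(\cH(\eta))$ is nonempty, hence Zariski dense. We can therefore choose $x\in X(E)$ with invertible last coordinate, and $w_1,w_2\in E^m$, such that $\varphi_i(w_i)=x$ and $\varphi_i$ is smooth at $w_i$.

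Let $\pi\colon X\to\A^{n-1}$ forget the last coordinate. It is \'etale at $x$, so it is injective on a neighborhood of $x$ in $X(E)$. Put $\psi_i=\pi\circ\varphi_i$, and choose a right inverse $B_i$ of the matrix $d\psi_i(w_i)$.

\step{3} Let $w_i'$ and $B_i'$ be approximations to $w_i$ and $B_i$ with entries in $k(t)$. For small $u_i\in\cO(W_i)^{n-1}$, put
\[
G(u_1,u_2)=\psi_1(w_1'+B_1'u_1)-\psi_2(w_2'-B_2'u_2)\in E^{n-1}.
\]
Fix a small $\theta>0$. For all sufficiently good approximations, the map $G(u_1,u_2)-u_1-u_2$ has Lipschitz constant at most $1/(2\Gamma)$ on the ball $\|u_i\|\le\theta$. Since $\psi_1(w_1)=\psi_2(w_2)$, we may also assume that $\|G(0,0)\|\le\theta/\Gamma$.

Start from $(0,0)$. At each stage write $G(u_1,u_2)=y_1+y_2$ as in Step 1, and replace $u_i$ by $u_i-y_i$. This at least halves $\|G\|$. By the ultrametric inequality we stay in the ball, so the process converges to a zero of $G$.

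\step{4} At this zero, the points $\varphi_1(w_1'+B_1'u_1)$ and $\varphi_2(w_2'-B_2'u_2)$ of $X(E)$ are close to $x$ and have the same projection. Hence they are equal. The coordinates of the first are meromorphic on $W_1$, and those of the second are meromorphic on $W_2$. They therefore glue to meromorphic functions on $\PP^{1,\mathrm{an}}$, that is, to elements of $k(t)$. This gives a point of $X(k(t))$. \qed

\section{A bilinear estimate over $\Z[t]$}\label{sec:bilinear}

Given $b$, $c$ and $Q\ge P$, we attach to $\alpha\in\T_{b+c}$ the set
\[
A(\alpha)=A_{b,c}(\alpha)=\{U\in V_b(P):\|U\alpha\|\le1/Q\}.
\]
For any fixed $\Gamma\geq 1$ and any $\beta\in\T_c$, we have
\begin{equation}\label{eq:translate}
\#\{U\in V_b(\Gamma P):\|U\alpha-\beta\|\le\Gamma/Q\}\ll\#A(\alpha).
\end{equation}
Indeed, the set on the left splits into $O(1)$ parts whose difference sets lie in $A(\alpha)$. This section is devoted to the following estimate.

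\begin{proposition}\label{prop:bilinear}
For each $m\ge1$ there is an integer $C=C(m)$ such that for all $b\ge1$, with $c=mb$ and $Q=P^m$,
\[
\int_{\T_{b+c}}\Big(\frac{\#A(\alpha)}{P^{b+1}}\Big)^{C}d\alpha\ll P^\varepsilon(PQ)^{-(b+c+1)}.
\]
\end{proposition}

\subsection{Two lemmas on polynomials}

\begin{lemma}\label{lem:gcd}
Let $\Psi$ be a nonzero integral polynomial of degree at most $D$ in $l$ variables, with $D$ and $l$ bounded. Let $M$ be an integer with $0<|M|\le P^{O(1)}$. Then there is $x\in\Z^l$ with $|x|\ll P^\varepsilon$ and
\[
\gcd(M,\Psi(x))\ll P^\varepsilon\cont(\Psi).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the number of positive divisors of $M$, and put $N=D\tau$. Then $N\ll P^\varepsilon$ for every $\varepsilon>0$. The gcd takes some value $q$ on a subset of $\{0,\dots,N\}^l$ of density at least $1/\tau>D/(N+1)$. By the Schwartz--Zippel lemma, no nonzero polynomial of degree at most $D$ vanishes on this subset. So the matrix of values of the monomials of degree at most $D$ has a nonzero maximal minor $\Delta\ll N^{O(1)}$. By Cramer's rule, $q$ divides $\Delta\cont(\Psi)$.
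\end{proof}

The next lemma bounds a Chow weight from below. Using such weights to compare heights with successive minima goes back to Soul\'e \cite{Soule} and Zhang \cite{Zhang}.

\begin{lemma}\label{lem:weight}
Let $w_1,\dots,w_\rho$ be linearly independent complex binary forms of degree $n$ with no common zero. Let $N_1\ge\dots\ge N_\rho\ge1$. Then the polynomial $\Res\big(\sum x_iw_i,\sum y_iw_i\big)$ contains a monomial whose value at $x_i=y_i=N_i$ is at least $(N_2\cdots N_\rho)^2$.
\end{lemma}

\begin{proof}
Give $x_i$ and $y_i$ the weight $g_i=\log N_i$. We must show that the weighted degree $\omega$ of the resultant is at least $2\sum_i g_i-2g_1$. By continuity and homogeneity, we may assume that the $g_i$ are integers.

The forms $z^{g_1-g_i}w_i$ generate an ideal sheaf $I$ of finite colength on $\PP^1\times\Spec\C[[z]]$. The resultant of two general linear combinations of them vanishes to order $2ng_1-\omega$ in $z$. This order is their intersection number, which is the sum of the Samuel multiplicities of $I$. By Lech's inequality \cite{Lech} for regular local rings of dimension two, it is at most twice the colength of $I$.

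For $0\le j<g_1$, the forms $w_i$ with $g_i\ge g_1-j$ have a greatest common divisor of degree at most $n+1-\#\{i:g_i\ge g_1-j\}$. Filtering by powers of $z$ and summing over $j$, we see that the colength of $I$ is at most $(n+1)g_1-\sum_ig_i$. Hence $2ng_1-\omega\le2(n+1)g_1-2\sum_ig_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bilinear}}\ 

\step{1} It suffices to prove the following claim. Let $\kappa\ge1$ and $b\ge0$. Assume that
\[
2b\le c\le\kappa(b+1),\qquad P\le Q\le P^\kappa,
\]
and put $R=b+c+1$. Then there is $C'=C'(\kappa)$ such that for $0<\delta\le1$,
\begin{equation}\label{eq:level}
\meas\{\alpha:\#A(\alpha)\ge\delta P^{b+1}\}\ll P^{O(\varepsilon)}\delta^{-C'}(PQ)^{-R}.
\end{equation}

To see this, let $c=mb$, and put $b'=\lfloor b/2\rfloor$, $h=b-b'$ and $c'=c+h$. Suppose that $\#A_{b,c}(\alpha)\ge\delta P^{b+1}$. Fixing $h$ coefficients and taking differences, we find that each of the sets
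\[
B_i=\{U\in V_{b'}(2P):\|t_i^hU\alpha\|\le2/Q\},\qquad i=0,1,
\]
has $\gg\delta P^{b'+1}$ elements. Some translate of $B_1$ meets $B_0$ in $\gg\delta^2P^{b'+1}$ elements. Every monomial of degree $c'$ is divisible by $t_0^h$ or $t_1^h$. Taking differences again and using \eqref{eq:translate}, we get $\#A_{b',c'}(\alpha)\gg\delta^2P^{b'+1}$. The claim applies to $(b',c')$ with $\kappa=2m+2$. The proposition then follows by a dyadic decomposition in $\delta$.

We now prove \eqref{eq:level}. It is trivial for $\delta\le P^{-b-1}$ if $C'\ge(\kappa+1)^2$. So assume that $\delta>P^{-b-1}$, and fix $\alpha$ in the level set. Then $A(\alpha)\ne\{0\}$.

Let $g$ be the primitive greatest common divisor of the forms in $A(\alpha)$. Put $n=b-\deg g$ and $A'=g^{-1}A(\alpha)\subset V_n$. By Gelfond's inequality, $|U|\ll P$ for $U\in A'$. For $f,f'\in V_n\otimes\R$, define
\[
\Psi(f,f',z)=\Res(f,f')\,f(1,z)^{\ell},\qquad \ell=c+1-n.
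\]
Up to sign, this is the determinant of the Sylvester map
\begin{equation}\label{eq:sylvester}
V_c\oplus V_{n-1}\to V_{n+c},\qquad (W,W')\mapsto fW+f'(t_1-zt_0)^\ell W'.
\end{equation}
For a list $v=(v_i)$ in $V_n$, write $\Psi_v(x,y,z)=\Psi(\sum x_iv_i,\sum y_iv_i,z)$.

\step{2} We show that there is a list $v$ of $O(1)$ elements of $A'$ with
\begin{equation}\label{eq:height}
|\Psi_v|/\cont(\Psi_v)\gg\delta^{\kappa+3}P^R.
\end{equation}

Let $\Lambda$ be the lattice generated by $A'$, let $\rho$ be its rank, and let $\mathcal K$ be the convex hull of $A'$. Denote the successive minima of $\Lambda$ with respect to $\mathcal K$ by $1/N_i$. Let $w_1,\dots,w_\rho$ be independent vectors attaining them. Then
\[
P\gg N_1\ge\dots\ge N_\rho\ge1,\qquad N_1\cdots N_\rho\gg\#A'\ge\delta P^{b+1}.
\]
Since $\rho\le n+1$, it follows that
\begin{equation}\label{eq:degg}
P^{b-n}\ll\delta^{-1},\qquad N_1\gg\delta^{1/(b+1)}P.
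\end{equation}
The $w_i$ have no common zero. By Lemma \ref{lem:weight}, $\Psi_w$ contains a monomial whose value at $x_i=y_i=N_i$ and $z=1$ is at least
\[
(N_2\cdots N_\rho)^2N_1^\ell\gg\delta^2P^{2b}\cdot\delta^{\ell/(b+1)}P^\ell\ge\delta^{\kappa+3}P^R.
\]
The coefficient of this monomial is a nonzero multiple of $\cont(\Psi_w)$. Moreover, $\mathcal K$ contains $\sum x_iw_i$ whenever $|x_i|\le N_i/\rho$ for all $i$. Therefore
\begin{equation}\label{eq:sup}
\sup\{|\Psi(f,f',z)|:f,f'\in\mathcal K,\ |z|\le1\}\gg\cont(\Psi_w)\,\delta^{\kappa+3}P^R.
\end{equation}

We build the list $v$ in two parts. First take $\rho$ elements of $A'$ spanning a parallelepiped of maximal volume. Every point of $\mathcal K$ is a combination of them with coefficients in $[-1,1]$. So the supremum in \eqref{eq:sup} is $\ll|\Psi_v|$.

Next, lift $\alpha$ to a real functional $\tilde\alpha$. Consider the lattice of vectors
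\[
\big(U/P,\ Q(U\tilde\alpha-\mu)\big),\qquad U\in V_b,\quad \mu\in\operatorname{Hom}(V_c,\Z).
\]
Its points in the unit cube project onto $A(\alpha)$. By Minkowski's second theorem, independent vectors attaining the successive minima which are at most $1$ generate a subgroup of bounded index in the group generated by these points. Add the corresponding elements of $A'$ to the list. Then $v$ generates a subgroup of bounded index in $\Lambda$. So a bounded multiple of $\Psi_w$ is obtained from $\Psi_v$ by an integral substitution, and $\cont(\Psi_v)\ll\cont(\Psi_w)$. This proves \eqref{eq:height}.

\step{3} Let $u_1,\dots,u_4\in A'$ be arbitrary. For $l=1,3$, consider the polynomial
\[
\Psi\Big(u_l+\sum x_iv_i,\ u_{l+1}+\sum y_iv_i,\ z\Big).
\]
Its part of top degree in $(x,y)$ is $\Psi_v$. Hence its norm is at least $|\Psi_v|$, and its content divides $\cont(\Psi_v)$. For $l=1$, evaluate it at a suitable point of a bounded grid. For $l=3$, apply Lemma \ref{lem:gcd}. We obtain forms $U_1,\dots,U_4$ and integers $z_1,z_2\ll P^\varepsilon$ with the following properties:
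\begin{itemize}
\item each $U_l-u_l$ is an integral combination of the $v_i$, with coefficients $\ll P^{\varepsilon/2}$;
\item the integers $M_1=\Psi(U_1,U_2,z_1)$ and $M_2=\Psi(U_3,U_4,z_2)$ satisfy $|M_1|\gg|\Psi_v|$ and $\gcd(M_1,M_2)\ll P^\varepsilon\cont(\Psi_v)$.
\end{itemize}
In particular, $U_1$ and $U_2$ are coprime.

Let $L$ be the kernel of the map
\[
V_c^4\to V_{n+c},\qquad (W_l)\mapsto\sum U_lW_l,
\]
which is onto over $\Q$. The covolume $\det L$ is the Euclidean norm of the vector of maximal minors of this map, divided by their gcd. By \eqref{eq:sylvester} and the Cauchy--Binet formula, $M_1$ and $M_2$ are integral combinations of these minors, with coefficients $\ll P^{O(\varepsilon)}$. So \eqref{eq:height} gives
\[
\det L\gg P^{-O(\varepsilon)}\delta^{\kappa+3}P^R.
\]

Since $c\ge2n$, the forms $U_1$ and $U_2$ generate all of $V_c\otimes\Q$. Any element of $L\otimes\Q$ can therefore be reduced, by monomial multiples of Koszul relations, to one with $W_3=W_4=0$. That element is itself a combination of such multiples. Hence $L\otimes\Q$ is spanned by vectors of $L$ of norm $\ll P^{1+\varepsilon}\le P^\varepsilon Q$. Consequently,
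\begin{equation}\label{eq:syzygies}
\begin{aligned}
\frac{\#(L\cap V_c(Q)^4)}{Q^{4(c+1)}}&\ll\frac{P^{O(\varepsilon)}}{Q^{n+c+1}\det L}\\
&\ll P^{O(\varepsilon)}\delta^{-2\kappa-3}(PQ)^{-R}.
\end{aligned}
\end{equation}
In the last step we used $Q^{b-n}\ll\delta^{-\kappa}$, which follows from \eqref{eq:degg}.

\step{4} For $G=(G_l)\in V_b(P^{1+\varepsilon})^4$, put
\[
\Omega(G)=\{\alpha'\in\T_{b+c}:\|G_l\alpha'\|\le P^\varepsilon/Q\ \text{ for }l=1,\dots,4\}.
\]
Majorize its indicator function by a product of $4(c+1)$ Fej\'er kernels of length $\lfloor Q/(4P^\varepsilon)\rfloor$, and integrate. This gives
\[
\meas\Omega(G)\ll P^{O(\varepsilon)}Q^{-4(c+1)}\,\#\Big\{W\in V_c(Q)^4:\sum G_lW_l=0\Big\}.
\]

Let $\mathcal G$ be the set of all quadruples $G=(gU_1,\dots,gU_4)$ produced by Step 3, as $\alpha$ runs over the level set. It has $\ll P^{4(b+1)+O(\varepsilon)}$ elements. By \eqref{eq:syzygies}, each $G\in\mathcal G$ satisfies
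\[
\meas\Omega(G)\ll P^{O(\varepsilon)}\delta^{-2\kappa-3}(PQ)^{-R}.
\]
For fixed $\alpha$, each $G$ arises from $\ll P^{O(\varepsilon)}$ quadruples $(u_l)$, and $\alpha\in\Omega(G)$ whenever it arises. So every $\alpha$ in the level set lies in $\Omega(G)$ for $\gg\delta^4P^{4(b+1)-O(\varepsilon)}$ elements $G\in\mathcal G$. Summing the measures over $\mathcal G$ proves \eqref{eq:level}, with $C'=\max\{2\kappa+7,(\kappa+1)^2\}$. \qed

\section{The circle method for polynomials}\label{sec:global}

Let $k$ be a number field of degree $r$. Choose an algebraic integer $\xi\in k$ with $\Q(\xi^d)=k$, and put $\fo=\Z[\xi]$. We count polynomials according to the distribution of
\begin{equation}\label{eq:random}
T=\sum_{j=0}^{r-1}\xi^j\,(T_{j1}+\dots+T_{jd})\in\fo\otimes V_b,
\end{equation}
where the $T_{jl}$ are independent and uniform on $V_b(P)$. For a functional $\beta\in\operatorname{Hom}(\fo\otimes V_{db},\R/\Z)$, put $S(\beta)=\E\,\ee(\beta(T^d))$.

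\subsection{A mean value estimate}

\begin{proposition}\label{prop:mean}
There is an even integer $s=s(d,r)$ such that for every $b\ge1$,
\[
\int|S(\beta)|^s\,d\beta\ll P^{\varepsilon-dr(db+1)}.
\]
\end{proposition}

\begin{proof}
Let $\mu$ be the law of the difference of two independent uniform elements of $V_b(P)$. Its Fourier transform $\hat\mu$ is nonnegative. For $\alpha\in\T_{mb}$, put
\[
\Phi_m(\alpha)=\E\,\ee(\alpha(U_1\cdots U_m))\ge0,
\]
where the $U_i$ are independent with law $\mu$. We claim that there are integers $s_m$, independent of $b$, such that
\begin{equation}\label{eq:multilinear}
\int\Phi_m^{s_m}\ll P^{\varepsilon-m(mb+1)}.
\end{equation}
For $m=1$ we can take $s_1=1$.

Assume \eqref{eq:multilinear} for some $m$. Let $\nu$ be the law of a sum of $s_m$ independent products $U_1\cdots U_m$, so that $\hat\nu=\Phi_m^{s_m}$. It is supported on $V_{mb}(\Gamma P^m)$ for some fixed integer $\Gamma$. By \eqref{eq:multilinear}, its point masses are $\ll P^{\varepsilon-m(mb+1)}$. Hence $\nu\ll P^\varepsilon\mu'$, where $\mu'$ is the law of the difference of two independent uniform elements of $V_{mb}(\Gamma P^m)$. By Jensen's inequality and the positivity of $\hat\mu$,
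\begin{align*}
\Phi_{m+1}(\alpha)^{s_m}&\le\sum_U\mu(U)\hat\nu(U\alpha)=\sum_W\nu(W)\hat\mu(W\alpha)\\
&\ll P^\varepsilon\sum_W\mu'(W)\hat\mu(W\alpha)=P^\varepsilon\sum_U\mu(U)\hat\mu'(U\alpha).
\end{align*}
Divide $\T_{mb}$ into cubes of side $P^{-m}$. Since $\hat\mu'$ is a product of Fej\'er kernels normalized to be $1$ at the origin, its maxima on these cubes have bounded sum. By \eqref{eq:translate}, the last expression is therefore $\ll P^\varepsilon\#A(\alpha)/P^{b+1}$, with $c=mb$ and $Q=P^m$. Proposition \ref{prop:bilinear} now gives \eqref{eq:multilinear} for $m+1$, with $s_{m+1}=C(m)s_m$.

Fix $j$, and apply the Cauchy--Schwarz inequality once in each of the variables $T_{j1},\dots,T_{jd}$. We get $|S(\beta)|^{2^d}\le\Phi_d(\beta_j)$, where $\beta_j(W)=d!\,\beta(\xi^{jd}W)$. The elements $\xi^{jd}$ form a basis of $k$. So $\beta\mapsto(\beta_j)$ is a surjective homomorphism onto $\T_{db}^r$, and preserves measure. We may take $s=r2^ds_d$.
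\end{proof}

\subsection{Nonsingular local zeros}

\begin{lemma}\label{lem:nonsingular}
Let $a_i$ and $I_j$ be as in Theorem \ref{thm:global}, and let $e=\deg a_i$. Let $L$ be a field containing $k$. Suppose that each $\sum_{i\in I_j}a_iT_i^d$ has a nontrivial zero in binary forms of degree at most $b_0$ over $L$. Let $b$ be a multiple of $d-1$, large in terms of $b_0$, $d$ and $e$. Then the map
\[
(L\otimes V_b)^{I_1\cup\dots\cup I_{2d}}\to L\otimes V_{db+e},\qquad (T_i)\mapsto\sum a_iT_i^d
\]
has a zero at which its differential is onto.
\end{lemma}

\begin{proof}
Let $(y_i)_{i\in I_j}$ be the given zero. We may assume that its entries have no common factor. Denote their degree by $b_j$, and let $J_j$ be the ideal generated by the forms $a_iy_i^{d-1}$ with $i\in I_j$. Every zero of $J_j$ on $\PP^1$ is a zero of some $a_i$ with $i\in I_j$. So for $j\ne j'$, the ideal $J_j+J_{j'}$ has no zeros. It therefore contains all forms of degree $b+e$.

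For $0\le l\le d-1$, let $m_l$ be the monomial of degree $b$ with
\[
m_l^{d-1}=t_0^{lb}\,t_1^{(d-1-l)b}.
\]
For $j\in\{2l+1,2l+2\}$, choose a monomial $x_j$ of degree $b-b_j$ dividing $m_l$. Put $T_i=x_jy_i$ for $i\in I_j$. This is a zero of the map. The image of the differential is the part of degree $db+e$ of the ideal $\sum_jx_j^{d-1}J_j$. It contains $m_l^{d-1}V_{b+e}$ for every $l$, and hence every monomial of degree $db+e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}\ 

\step{1} Take $s$ from Proposition \ref{prop:mean}. We may assume that $a_i\in\fo\otimes V_e$, and that the indices in no $I_j$ are exactly $1,\dots,2s$.

The Ax--Kochen theorem \cite{AK} for systems states the following. Given $d$ and $\rho$, for all but finitely many $p$, any $\rho$ forms of degree $d$ over $\Q_p$ in more than $\rho d^2$ variables have a common nontrivial zero.

Since $\#I_j>d^3$, we can fix $b_0$ with $\#I_j\cdot(b_0+1)>d^2(db_0+e+1)$ for all $j$. Restrict scalars from $k_v$ to $\Q_p$, noting that $[k_v:\Q_p]\le r$. We see that the hypothesis of Lemma \ref{lem:nonsingular} holds over $k_v$ for almost all $v$. By assumption (2), it holds for all $v$ after increasing $b_0$. Fix $b\ge e$ as in the lemma.

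Substitute \eqref{eq:random} for each $T_i$. The equation $\sum a_iT_i^d=0$ becomes a system $\mathbf F$ of $R=r(db+e+1)$ integral forms of degree $d$. Write $\mathbf F=\mathbf F_1+\mathbf F_2$, where $\mathbf F_1$ collects the terms with $i\le2s$. By Lemma \ref{lem:nonsingular}, both $\mathbf F_2$ and $\mathbf F$ have nonsingular zeros over $\R$ and over every $\Q_p$.

Choose the $T_i$ independently. The probability that $\mathbf F=0$ is $\int G_1G_2\,d\alpha$, where $\alpha$ runs over $\operatorname{Hom}(\fo\otimes V_{db+e},\R/\Z)\cong(\R/\Z)^R$, and
\[
G_1(\alpha)=\prod_{i\le2s}S(a_i\alpha),\qquad G_2(\alpha)=\prod_{i>2s}S(a_i\alpha).
\]

\step{2} We show that
\begin{equation}\label{eq:L1}
\int|G_1|\ll P^{\varepsilon-dR}.
\end{equation}
Since $s$ is even, $|S|^s$ is the Fourier transform of a probability measure on $\fo\otimes V_{db}$. This measure is supported on elements of size $\ll P^d$. By Proposition \ref{prop:mean}, its point masses are $\ll P^{\varepsilon-dr(db+1)}$.

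For $i\ne j$, the integral of $|S(a_i\alpha)S(a_j\alpha)|^s$ is the probability that two independent samples satisfy $a_iW+a_jW'=0$. As $a_i$ and $a_j$ are coprime, the solutions form a lattice of rank $r(db-e+1)$. So the integral is
\[
\ll P^{2\varepsilon-2dr(db+1)+dr(db-e+1)}=P^{2\varepsilon-dR}.
\]
Group the factors of $G_1$ into $s$ pairs. H\"older's inequality then gives \eqref{eq:L1}.

\step{3} Put $X=P^{1/(4R+6)}$. The major arcs consist of the points $\alpha=\mathbf a/q+\gamma$ with $q\le X$, $\gcd(\mathbf a,q)=1$ and $|\gamma|\le XP^{-d}$. They are disjoint, and have total measure $\ll X^{2R+1}P^{-dR}$. Splitting the variables into residue classes modulo $q$, we have on these arcs
\begin{equation}\label{eq:major}
G_i(\alpha)=\sigma_i(\mathbf a/q)\,\iota_i(P^d\gamma)+O(X^2/P),\qquad i=1,2.
\end{equation}
Here $\sigma_i(\mathbf a/q)$ is the average of $\ee(\mathbf a\cdot\mathbf F_i/q)$ over the residue classes, and $\iota_i(\gamma)$ is the average of $\ee(\gamma\cdot\mathbf F_i)$ over the real cube with coordinates in $[-1,1]$. The error term integrates to $O(P^{-dR-1/2})$.

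The Jacobian of $\mathbf F_2$ has rank $R$ somewhere, so the locus where its rank is smaller has positive codimension. This is the only hypothesis used in Birch's Weyl estimates \cite[Lemmas 4.3, 5.2 and 5.4]{Birch62}. They give $\eta>0$, which may depend on $b$, such that $G_2\ll X^{-\eta}$ outside the major arcs, and
\begin{equation}\label{eq:weyl}
\sigma_2(\mathbf a/q)\ll q^{-\eta},\qquad \iota_2(\gamma)\ll(1+|\gamma|)^{-\eta}.
\end{equation}
By \eqref{eq:L1}, the complement of the major arcs contributes $o(P^{-dR})$.

Integrating $|G_1|$ over the major arcs, and using \eqref{eq:L1} and \eqref{eq:major}, we find
\[
\Big(\sum_{q\le X}\sum_{\mathbf a}|\sigma_1(\mathbf a/q)|\Big)\int_{|\gamma|\le X}|\iota_1(\gamma)|\,d\gamma\ll X^\varepsilon.
\]
Both factors are $\gg1$, so both are $\ll X^\varepsilon$ for all large $X$. Combined with \eqref{eq:weyl} on dyadic ranges, this shows that
\[
\mathfrak S=\sum_q\sum_{\mathbf a}\sigma_1(\mathbf a/q)\sigma_2(\mathbf a/q),\qquad \mathfrak J=\int_{\R^R}\iota_1(\gamma)\iota_2(\gamma)\,d\gamma
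\]
converge absolutely. Therefore
\[
\int G_1G_2\,d\alpha=(\mathfrak S\mathfrak J+o(1))\,P^{-dR}.
\]

\step{4} By Fourier inversion, the image under $\mathbf F$ of the uniform measure on the real cube has a continuous density, whose value at $0$ is $\mathfrak J$. A nonsingular real zero can be scaled into the interior of the cube. So $\mathfrak J>0$ by the implicit function theorem. Likewise, $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities of $\mathbf F$ at $0$, and each of these is positive.

Hence $\mathbf F=0$ with probability $\gg P^{-dR}$. All the $T_i$ vanish with probability $\ll P^{-nr(b+1)}$. This is $o(P^{-dR})$, because $b\ge e$ and $n>d(d+1)$. So there is a zero in which some $T_i$ is nonzero. \qed

\section{Proofs of Theorem \ref{thm:main} and the corollaries}\label{sec:conclude}

It remains to make the coefficients coprime. Recall that $n_0=d^{d+4}$.

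\begin{lemma}\label{lem:coprime}
Let $k$ be a number field and $d\ge 2$. Assume that $d$ is odd or that $k$ is totally imaginary. Let $F$ be a diagonal form of degree $d$ in $dn_0$ variables over $k(t)$, and let $Z$ be a finite set of closed points of $\PP^1_k$. Then $F$ takes a nonzero value which is a unit at every point of $Z$.
\end{lemma}

\begin{proof}
The completion at a point of $Z$ is $L((\pi))$, with $L$ finite over $k$. Some $n_0$ coefficients have the same order modulo $d$. After rescaling the variables, they give a subform $\pi^aF_0$, where $F_0$ has unit coefficients.

The reduction of $F_0$ is isotropic at the finite places of $L$ by Corollary \ref{cor:zeros}(1), and at the infinite places by hypothesis. Skinner \cite{Skinner} proved the Hasse principle over any number field for nonsingular forms in more than $(d-1)2^d$ variables. So the reduction has a nontrivial zero over $L$, which is necessarily nonsingular. By Hensel's lemma, $F_0$ represents every element of $\pi L[[\pi]]$. Hence $F$ represents a nonzero $d$-th power, and so represents $1$, over $L((\pi))$. Now approximate these representations simultaneously by a vector over $k(t)$.
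\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Restriction of scalars replaces a form over $K$ by $[K:k(t)]$ forms of the same degree over $k(t)$. So we may assume that $K=k(t)$.

We use the reductions of Brauer \cite{Brauer} and Birch \cite{Birch57}. They state that if diagonal forms of each degree (respectively, each odd degree) in sufficiently many variables are isotropic over a field, then the same holds for systems of arbitrary forms (respectively, forms of odd degrees). It therefore suffices to treat one diagonal form of degree $d\ge2$, where $d$ is odd or $k$ is totally imaginary.

Put $N=d^{(d+4)(d-1)}$ and $n=2s+2dN$, with $s$ as in Theorem \ref{thm:global}. We claim that $dn_0n$ variables suffice. Split the form into $n$ subforms in $dn_0$ variables each. By Lemma \ref{lem:coprime}, we can choose nonzero values $c_1,\dots,c_n$ of these subforms, one after another, so that their divisors have pairwise disjoint supports. It is enough to show that $\sum c_iT_i^d$ is isotropic.

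Write $c_i=A_i/B_i$, with coprime binary forms $A_i$ and $B_i$ of the same degree. The forms $A_iB_i^{d-1}$ are pairwise coprime, and their degrees are divisible by $d$. Multiplying them by $d$-th powers of suitable forms, we obtain pairwise coprime forms $a_i$ of the same degree. Each $a_i/c_i$ is a $d$-th power in $k(t)$.

Choose disjoint sets $I_1,\dots,I_{2d}$ of size $N>d^3$. The corresponding subforms are isotropic over $k_v(t)$ for finite $v$ by Theorem \ref{thm:local}. For infinite $v$, substitute polynomials of large degree. This gives fewer equations of degree $d$ than unknowns. Such a system has a nontrivial zero over $\C$. When $d$ is odd, it has one over $\R$ by the Borsuk--Ulam theorem. Theorem \ref{thm:global} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:padic}]
Restrict scalars to $\Q_p(t)$, and combine Theorem \ref{thm:local} with Brauer's reduction.
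\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sections}]
By Theorem \ref{thm:main}, the generic fiber has a $k(B)$-point. It extends to a section by properness.
\end{proof}

\end{document}
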